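\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\SWF}{SWF}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\pr}{pr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Floer spectrum of the lattice Seiberg--Witten equations}
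\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R58; Secondary 57K41, 37B30, 81T25}
\keywords{Seiberg--Witten Floer spectrum, Bauer--Furuta invariant, Wilson--Dirac operator, Conley index, gluing}

\begin{document}
\begin{abstract}
We discretise Seiberg--Witten Floer theory.
On a triangulated rational homology three-sphere, we write down a quadratic ordinary differential equation in which every simplex carries finitely many variables and interacts only with its neighbours.
We prove that, for fine triangulations, the Conley index of a product of balls is a suspension of Manolescu's Floer spectrum.
On a triangulated four-manifold with boundary, the corresponding quadratic equations represent the relative Bauer--Furuta invariant.
Both statements are $\Pin(2)$-equivariant in the spin case.
The models are glued by coupling the variables next to the cut, and this gives a formula for the Floer spectrum of a three-manifold cut along a surface.
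The main ingredients are a free mirror field, a local gauge condition, and a H\"older estimate uniform in the mesh.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we construct a lattice version of Seiberg--Witten Floer theory and show that it recovers the continuum theory.
By a lattice version we mean finitely many variables on each simplex of a triangulation, subject to polynomial equations that couple adjacent simplices.

Manolescu~\cite{Man03} attached a spectrum $\SWF(Y)$ to a spin$^c$ rational homology three-sphere $Y$.
To a four-manifold bounded by $Y$ he attached a stable homotopy class in $\SWF(Y)$, the relative form of the Bauer--Furuta invariant~\cite{BF}.
These objects determine monopole Floer homology~\cite{LM}, and their $\Pin(2)$-equivariant version led to the disproof of the triangulation conjecture~\cite{Man16}.
They are defined by projecting the equations onto low eigenspaces.
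Each variable of the resulting model is spread over the whole manifold, so the model cannot be cut into pieces when the manifold is.

Furuta and Matsuo~\cite{FM} proposed to look for finite-dimensional models that remain local in space, so that gluing becomes a coupling of variables near the cut.
They solved a linear problem in this direction, by recovering the index of a Dirac operator from a Wilson--Dirac operator at a finite scale.
They left the nonlinear equations, the gauge symmetry and the boundary data for later.
Here we treat the nonlinear equations together with their boundary data, and we fix the gauge by a local condition.

Let us describe the model.
Let $X$ be a compact spin$^c$ four-manifold with boundary $Y$ and $b_1(X)=0$, triangulated by simplices of size $h$.
To each three-simplex $K$ of $Y$ we attach a vector $x_K\in\R^{16}$.
Half of it is a connection and a spinor, and the other half is a mirror field.
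Where the geometry is flat, our equation is
\begin{equation}\label{eq:intro}
 -\frac{dx_K}{dt}
 =\gamma\sum_{K'}\frac{\abs{K\cap K'}}{\abs{K}}\,
   \frac{1-\sigma(\nu)}{2}\,(x_K-x_{K'})+F(x_K).
\end{equation}
The sum is over the four neighbours of $K$, and $\sigma(\nu)$ is Clifford multiplication by the outward normal of the common face.
The involution $\gamma$ exchanges the two halves, and $F$ is a polynomial of degree two.
Similar expressions on the four-simplices give finitely many quadratic equations for $X$.

\begin{maintheorem}[Theorem~\ref{thm:main}]
Fix the data of Section~\ref{sec:equations} and a sufficiently large $R$.
For every sufficiently fine triangulation with simplices of bounded shape, the box $\{\abs{x_K}\le R\text{ for all }K\}$ is an isolating neighbourhood for the lattice flow.
Its Conley index $I_h$ satisfies
\[
 \SWF(Y)\cong\Sigma^{-V_h^- - n(Y)\C}\,I_h ,
\]
and the lattice equations on $X$ represent the relative Bauer--Furuta invariant of $X$ in $I_h$.
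These identifications are $S^1$-equivariant, and $\Pin(2)$-equivariant in the spin case.
\end{maintheorem}

Here $V_h^-$ is the part of the lattice space on which the linear part of the equation lies below a small positive level, and $n(Y)$ is Manolescu's correction term.
Section~\ref{sec:gluing} draws two consequences from locality.
The model of a four-manifold cut along a rational homology sphere is obtained by coupling the equations of the two sides.
If $Y=Y_1\cup_\Sigma Y_2$ is cut along a surface, then
\[
 I_h\simeq\bigl(\cP(Y_1)\times_{\cP(\Sigma)}\cP(Y_2)\bigr)^+ ,
\]
where $\cP(Y_i)$ is a space of paths defined by the equations on $Y_i$ alone, and $+$ denotes one-point compactification.

The mirror field is there because of fermion doubling~\cite{NN}.
A Wilson term needs an involution that anti-commutes with the Dirac operator, and the self-adjoint operator of Floer theory comes with none.
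We therefore add a second copy of this operator with the opposite sign.
In the continuum the second copy is linear and decoupled, so it only suspends the invariants.
On the lattice the Wilson term mixes the two copies at high frequencies.
On a four-manifold the mirror has an index, which we cancel by finitely many variables and equations placed in one small ball.
Apart from this correction, all couplings are between neighbours.

The proof compares the lattice equations and Manolescu's approximation with a common intermediate problem, whose nonlinear term has finite rank.
For such a nonlinear term, norm-resolvent convergence of the linear part suffices.
To reach it we must control a pointwise quadratic term on a box in the supremum norm, and $L^2$ estimates do not do this.
We prove that lattice sections satisfy
\[
 \abs{u(x)-u(y)}\le C\bigl(d(x,y)+h\bigr)^{1/2}\bigl(\sup\abs{u}+\sup\abs{P_hu}\bigr),
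\]
where $P_h$ is the Wilson--Dirac operator and $C$ does not depend on $h$.

Several ideas come from earlier work.
Linear index theorems for Wilson--Dirac operators are proved in~\cite{AFFMOY,FM}, and the Atiyah--Patodi--Singer index is treated on a regular lattice in~\cite{AFFFMOY}.
The combination of gauge fixing with a neutral partner field goes back to the Rome approach to chiral gauge theory~\cite{Rome}.
Our linear operator is the upwind finite volume scheme for a symmetric system, and Proposition~\ref{prop:resolvent} is the error estimate of Johnson, N\"avert and Pitk\"aranta~\cite{JNP} adapted to our setting.
The iteration over scales in the H\"older estimate follows Avellaneda and Lin~\cite{AL}.
Gluing of relative invariants along rational homology spheres is due to Manolescu~\cite{Man07}.
At the level of homology, gluing along surfaces is the subject of bordered Heegaard Floer theory~\cite{LOT}, and Wang~\cite{Wang} has a monopole version for torus boundaries.
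We know of no local finite-dimensional model of the Floer spectrum in the literature.

We do not obtain everything that one might hope for from~\cite{FM}.
The coefficients are computed from a smooth metric, so the model is not intrinsic to the PL structure.
The admissible values of $R$ and $h$ depend on the whole manifold, and the spaces $\cP(Y_i)$ are not claimed to be topological invariants of the pieces.
Only constant gauge transformations act on the lattice.

The equations are defined in Section~\ref{sec:equations}, and Section~\ref{sec:estimates} contains the estimates for the lattice operator.
Section~\ref{sec:conley} collects what we need from Conley theory.
In Section~\ref{sec:continuum} we study the continuum equations in our gauge.
The main theorem is proved in Section~\ref{sec:main}, and the gluing formulae in Section~\ref{sec:gluing}.

\section{Lattice Seiberg--Witten equations}\label{sec:equations}

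In this section, we write the Seiberg--Witten equations as a local elliptic system, add the mirror field, and discretise the result.

\subsection{Notation}

Let $Y$ be a closed connected Riemannian spin$^c$ three-manifold with $b_1(Y)=0$.
Let $X$ be a compact connected Riemannian spin$^c$ four-manifold with boundary $Y$, with a product collar and $b_1(X)=0$.
Put $\hX:=X\cup([0,\infty)\times Y)$.
To obtain the statements about $Y$ alone, omit everything that refers to $X$.

Let $G=S^1$.
For spin structures we may also take $G=\Pin(2)$, which acts on imaginary forms by the sign representation.
All subspaces, maps and homotopies are $G$-equivariant.
Fix a spin$^c$ connection $A_0$ on $\hX$ which, over the collar and the end, is pulled back from $Y$ and has flat determinant.
If $G=\Pin(2)$, we take the spin connection.

By a \emph{limit} of a sequence of sections over $\hX$ or $\R\times Y$, we mean a local limit of a subsequence after translations $t\mapsto t+t_i$.
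Over $\hX$ we require $t_i=0$ or $t_i\to\infty$, and in the second case the limit lives on $\R\times Y$.
We shall often bound a supremum over $t$ by bounding all limits.

\subsection{A local gauge condition}

Put
\[
 E^+:=iT^*\hX\oplus\Sp^+,\qquad E^-:=i\R\oplus i\Lambda^+\oplus\Sp^-,
\]
and let $D_0(a,\phi):=(-d^*a,\sqrt2\,d^+a,D_{A_0}\phi)$.
This is a Dirac operator from $E^+$ to $E^-$.
Fix a smooth function $\rho$ on $\hX$ with $d\rho=dt$ on the end, and put
\[
 D(a,\phi):=D_0(a,\phi)+(\ip{d\rho}{a},0,0).
\]
Its first component is $-e^{-\rho}d^*(e^\rho a)$, whose vanishing is our gauge condition.
In this gauge the Seiberg--Witten equations read
\[
 D(a,\phi)+Q(a,\phi)=0,\qquad Q(a,\phi):=(0,\omega_0-q(\phi),a\cdot\phi).
\]
Here $q$ is the usual quadratic map, and $\omega_0$ is a multiple of the self-dual curvature of the determinant of $A_0$.

On the end, write $a=c\,dt+b$ and identify both $E^\pm$ with $i\R\oplus iT^*Y\oplus\Sp$.
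Then $D_0=\partial_t+\ell_0$ and $D=\partial_t+\ell$, where
\begin{gather*}
 \ell_0(c,b,\phi)=(-d^*b,\ {*db}-dc,\ D_Y\phi),\qquad
 \ell(c,b,\phi)=\ell_0(c,b,\phi)+(c,0,0),\\
 Q(c,b,\phi)=(0,\ \tau(\phi),\ c\phi+b\cdot\phi),
\end{gather*}
and $\tau$ is quadratic.
The operators $\ell_0$ and $\ell$ are self-adjoint.

\subsection{The mirror field}

Fix a real number $\kappa$ outside the spectrum of $\ell_0$.
Let $D'\colon\Gamma(E^-)\to\Gamma(E^+)$ be the sum of $-D_0^*$ and a smooth bundle map that equals $\kappa$ on the end.
There $D'=\partial_t-\ell_0+\kappa$, so $D'$ is Fredholm from $L^2_1(\hX)$ to $L^2(\hX)$.

\begin{definition}\label{def:correction}
A \emph{correction} is a pair of finite-dimensional spaces $H_1\subset\Gamma(E^+)$ and $H_2\subset\Gamma(E^-)$ of smooth sections supported in the interior of $X$ such that
\[
 L^2_1(\hX)\oplus H_1\to L^2(\hX)\oplus H_2,\qquad(\psi,z)\mapsto(D'\psi+z,\pr\psi)
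\]
is an isomorphism.
Here $\pr$ is the $L^2$-orthogonal projection onto $H_2$.
\end{definition}

Corrections exist with support in any given ball.
Indeed, let $\zeta\ge0$ be a non-zero cut-off function on the ball, and take $H_1=\zeta\ker D'^*$ and $H_2=\zeta\ker D'$.
By unique continuation, $H_1$ is a complement of the image of $D'$, and $\pr$ maps $\ker D'$ isomorphically onto $H_2$.
We fix a correction.

On $E:=E^+\oplus E^-$, define
\[
 P(u^+,u^-):=(D'u^-,Du^+),\qquad Q(u^+,u^-):=(0,Q(u^+)).
\]
Then $P=P_0+\beta$, where $\beta$ is a bounded bundle map and $P_0=\sum_j\sigma(e_j)\nabla_{e_j}$ is skew-adjoint.
The symbol $\sigma$ is parallel and symmetric, and $\sigma(v)^2=\abs{v}^2$.
On the end, $\gamma:=\sigma(\partial_t)$ exchanges $E^+$ and $E^-$, and
\[
 P=\gamma(\partial_t+L),\qquad L:=\ell\oplus(\kappa-\ell_0),\qquad Q=\gamma\,n ,
\]
where the last equation defines $n$.
Put $\gamma_\pm:=(1\pm\gamma)/2$.
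The \emph{continuum equations} are
\begin{equation}\label{eq:continuum}
 \begin{cases}
 Pu+Q(u)+z=0,\quad \pr u=0,\quad z\in H_1&\text{on }\hX,\\
 \partial_tu+Lu+n(u)=0&\text{on }\R\times Y.
 \end{cases}
\end{equation}
A solution means a solution of either line, with $z=0$ in the second.

\subsection{The Wilson--Dirac operator of a triangulation}

Fix $\Lambda\ge1$.
A \emph{mesh of size $h$} is a smooth triangulation whose top simplices are $\Lambda$-bi-Lipschitz to the regular simplex of edge length $h$, with a point $p_K$ chosen in each top simplex $K$.
For $X$ we require that a four-simplex has at most one three-dimensional face in $Y$.
If it has one, then $p_K$ lies in that face and serves as its base point in the induced mesh of $Y$.
The edgewise subdivisions of the barycentric subdivision of any smooth triangulation give meshes with a fixed $\Lambda$ and $h\to0$.
We always assume that $h$ is small.

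Let $M$ be $Y$, $\R\times Y$ or $\hX$.
When $M=Y$, the symbol $P$ stands for $\gamma L$.
The \emph{cells} of $M$ are its top simplices, together with the products $\R\times K$ or $[0,\infty)\times K$ on the cylindrical part.
A \emph{lattice section} is a section of $E$ that is parallel along the geodesics from $p_K$ on each simplex $K$.
On the cylindrical part this is imposed for each $t$.
Let $\Gamma_h(M)$ be the space of $L^2$ lattice sections, and define $\Gamma_h(X)$ in the same way.
The orthogonal projection $\pi$ onto $\Gamma_h$ averages over simplices, so it does not increase the supremum norm.

On a face between cells $K$ and $K'$, let $\nu$ be the unit normal pointing out of $K$.
Put $[u]:=u_K-u_{K'}$ and $\{u\}:=(u_K+u_{K'})/2$.
For sections that are $L^2_1$ on each cell, define
\begin{equation}\label{eq:form}
\begin{aligned}
 \mathfrak a(u,v)
 :={}&\sum_{\text{cells}}\int\ip{P_0u}{v}
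 +\sum_{\text{faces}}\int\Bigl(-\ip{\sigma(\nu)[u]}{\{v\}}+\tfrac12\ip{[u]}{[v]}\Bigr)\\
 ={}&-\sum_{\text{cells}}\int\ip{u}{P_0v}
 +\sum_{\text{faces}}\int\Bigl(\ip{\sigma(\nu)\{u\}}{[v]}+\tfrac12\ip{[u]}{[v]}\Bigr).
\end{aligned}
\end{equation}
The second line follows by integration by parts.
The term $\frac12\ip{[u]}{[v]}$ is the Wilson term.
Adding the two lines gives
\begin{equation}\label{eq:positive}
 \mathfrak a(v,v)=\frac12\sum_{\text{faces}}\int\abs{[v]}^2 .
\end{equation}

\begin{definition}
The \emph{Wilson--Dirac operator} $P_h$ on $\Gamma_h(M)$ is defined by
\[
 \ip{P_hu}{v}_{L^2}=\mathfrak a(u,v)+\ip{\beta u}{v}_{L^2}
\]
for all lattice sections $v$ that are $L^2_1$ in $t$.
Its domain consists of the $u$ that are $L^2_1$ in $t$ and, if $M=\hX$, satisfy the matching condition
\[
 \gamma_+u(0)=\gamma_+(u|_Y).
\]
Here $u(0)$ is the trace from the end and $u|_Y$ is the trace from $X$.
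\end{definition}

If $v$ is supported on one cell $K$, each face contributes $\frac12\ip{(1-\sigma(\nu))[u]}{v}$, as in \eqref{eq:intro}.
For a cell of the end, the contribution of the face $t=0$ vanishes by the matching condition.
Thus $P_hu$ is well defined in $L^2$.
The formula is local, and we apply it also to sections that are only locally square integrable.

Let $V_h:=\Gamma_h(Y)$, and write the Wilson--Dirac operator of $Y$ as $\gamma L_h$.
Then $P_h=\gamma(\partial_t+L_h)$ on the cylindrical part.
The operator $L_h$ is symmetric.
Indeed, the Wilson term is symmetric and commutes with $\gamma$, the rest of $\mathfrak a$ is skew and anti-commutes with $\gamma$, and $\gamma\beta$ is symmetric.
The restriction of $P_hu$ to $X$ depends only on $u|_X$ and $g:=\gamma_-u(0)$.
We denote it by $P_h(u,g)$.

\subsection{The lattice equations}

Put
\[
 U_h:=\Gamma_h(X)\oplus\gamma_-V_h\oplus H_1,\qquad W_h:=\Gamma_h(X)\oplus H_2 .
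\]

\begin{definition}
The \emph{lattice Seiberg--Witten system} $\cS_h$ consists of the vector field $v_h$ on $V_h$ and the maps $f_h\colon U_h\to W_h$ and $r_h\colon U_h\to V_h$ given by
\begin{align*}
 v_h(x)&:=L_hx+\pi n(x),\\
 f_h(u,g,z)&:=\bigl(P_h(u,g)+\pi Q(u)+\pi z,\ \pr u\bigr),\\
 r_h(u,g,z)&:=\gamma_+(u|_Y)+g .
\end{align*}
The \emph{box of radius $R$} is the pair of sets $\{\sup\abs{x}\le R\}\subset V_h$ and $\{\sup\abs{u},\sup\abs{g},\abs{z}\le R\}\subset U_h$.
\end{definition}

A zero $e$ of $f_h$, followed by a forward orbit of $\dot x=-v_h(x)$ from $r_h(e)$, is the same thing as a lattice section on $\hX$ satisfying $P_hu+\pi Q(u)+\pi z=0$ and $\pr u=0$.

\section{Elliptic estimates on a triangulation}\label{sec:estimates}

In this section, constants depend on the continuum data and on $\Lambda$, and not on the mesh.

\subsection{Convergence of the resolvent}

Put $\mu_0:=2\sup\abs{\beta}+1$.

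\begin{proposition}\label{prop:resolvent}
For $\mu_0\le\mu\le1/h$, the operators $P+\mu$ and $P_h+\mu$ are invertible, and
\[
 \norm{(P_h+\mu)^{-1}\pi-(P+\mu)^{-1}}_{L^2\to L^2}\le C(h/\mu)^{1/2}.
\]
\end{proposition}

\begin{proof}
Since $P_0$ is skew-adjoint, $P+\mu$ has an inverse of norm at most $2/\mu$.
By \eqref{eq:form}, the adjoint of $P_h$ is the Wilson--Dirac operator built from $-\sigma$ and $\beta^*$, with $\gamma_-$ in the matching condition.
By \eqref{eq:positive}, both $P_h+\mu$ and its adjoint are bounded below by $\mu/2$.
Hence $P_h+\mu$ is invertible.

Let $y\in L^2$, $w:=(P+\mu)^{-1}y$ and $u:=(P_h+\mu)^{-1}\pi y$.
Ellipticity gives $\norm{w}_{L^2_1}\le C\norm{y}$.
Put $\eta:=w-\pi w$ and $e:=u-\pi w$.
The Poincar\'e and trace inequalities on the simplices give
\[
 \norm{\eta}\le Ch\norm{y},\qquad
 \sum_{\text{cells}}\int_{\partial K}\abs{\eta}^2\le Ch\norm{y}^2 .
\]
For the trace at $t=0$ we have used $\norm{\eta(0)}^2\le2\norm{\eta}\norm{\partial_t\eta}$.
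The section $w$ has no jumps and $\eta$ is orthogonal to $\Gamma_h$.
Therefore
\[
 \mathfrak a(e,e)+\ip{(\beta+\mu)e}{e}=\mathfrak a(\eta,e)+\ip{\beta\eta}{e}.
\]
We evaluate $\mathfrak a(\eta,e)$ by the second line of \eqref{eq:form}.
On each cell, $P_0e$ is $O(\abs{e})$ apart from the term $\gamma\partial_te$, which is orthogonal to $\eta$.
By \eqref{eq:positive}, we obtain
\[
 \mathfrak a(e,e)+\frac\mu2\norm{e}^2\le Ch\norm{y}\norm{e}+Ch^{1/2}\norm{y}\,\mathfrak a(e,e)^{1/2}.
\]
Hence $\mu\norm{e}^2\le Ch\norm{y}^2$.
Since $u-w=e-\eta$ and $h\le(h/\mu)^{1/2}$, the estimate follows.
\end{proof}

\subsection{The H\"older estimate}

\begin{proposition}\label{prop:holder}
Let $M$ be $\R\times Y$ or $\hX$, and let $u$ be a bounded lattice section that lies locally in the domain of $P_h$.
For nearby points $x$ and $y$, with fibres identified by parallel transport, we have
\[
 \abs{u(x)-u(y)}\le C\bigl(d(x,y)+h\bigr)^{1/2}\bigl(\sup\abs{u}+\sup\abs{P_hu}\bigr).
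\]
\end{proposition}

\begin{proof}
Normalise the last factor to be $1$ and fix $x$.
Write $\langle w\rangle_r$ for the root mean square of $w$ over $B(x,r)$.
Put
\[
 \omega(r):=\min_k\,\langle u-k\rangle_r ,
\]
where $k$ runs over the sections that are parallel along geodesics from $x$.
The minimiser $k_r$ satisfies $\abs{k_r}\le1$.
Let $r_0\le1/\mu_0$ be small, and let $h/\delta\le r\le r_0$ with a small $\delta$ to be chosen.

We first approximate $u$ by a continuum section.
Let $k'$ be the lattice section that agrees with $k_r$ at the base points.
It has no jump at $t=0$, its other jumps are $O(h)$, and so $\abs{k'-k_r}\le Ch$ and $\abs{P_hk'}\le C$.
Take a cut-off function supported in $B(x,r/2)$, equal to $1$ on $B(x,r/3)$ and with gradient $O(1/r)$.
Let $\chi$ take, on each simplex, the value of this function at the base point.
Multiplication by $\chi$ preserves the matching condition, and its commutator with $P_h$ has norm $O(1/r)$.
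Thus $v:=\chi(u-k')$ lies in the domain, and $y:=(P_h+1/r)v$ is supported in $B(x,r)$ and satisfies
\[
 \langle y\rangle_r\le C(\omega(r)/r+1).
\]
Put $w:=(P+1/r)^{-1}y$.
Proposition~\ref{prop:resolvent} gives $\langle v-w\rangle_r\le C\delta^{1/2}(\omega(r)+r)$.
On $B(x,r/4)$ we have $Pw=P_h(u-k')+(v-w)/r$.
Hence
\[
 r\langle Pw\rangle_{r/4}\le C(\delta^{1/2}\omega(r)+r).
\]

By local solvability of the elliptic operator $P$, we can write $w=w_0+w_1$ on $B(x,r/4)$ with $Pw_0=0$ and $\langle w_1\rangle_{r/4}\le Cr\langle Pw\rangle_{r/4}$.
The interior estimate gives $r\abs{\nabla w_0}\le C(\omega(r)+r)$ on $B(x,r/8)$.
Consequently, for $0<\theta<1/8$,
\[
 \omega(\theta r)\le C\theta\,\omega(r)+C_\theta\bigl(\delta^{1/2}\omega(r)+r\bigr).
\]
Choose $\theta$ and then $\delta$ so that the total coefficient of $\omega(r)$ is at most $\theta^{1/2}/2$.
Iterating from $r_0$, we get $\omega(r)\le Cr^{1/2}$ for $h\le r\le r_0$.

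We next pass to pointwise values.
Let $r$ be a fixed large multiple of $h$.
On a simplex of $X$, the norm of $u-k'$ is constant, so it is $O(h^{1/2})$ on the simplex containing $x$.
On the cylindrical part, $\partial_t(u-k')=-L_h(u-k')+O(1)$.
Its root mean square over a time interval of length $h$ in the cell of $x$ is therefore $O(h^{-1/2})$, and the same pointwise bound follows.
Since $\abs{k_{2r}-k_r}\le Cr^{1/2}$, summation gives $\abs{u(x)-k_r(x)}\le Cr^{1/2}$ for all $h\le r\le r_0$.
Finally, take $r=2(d(x,y)+h)$ and compare the minimisers for $x$ and $y$ on the intersection of their balls.
\end{proof}

\begin{corollary}\label{cor:compact}
Let $h_i\to0$, and let $u_i$ be bounded lattice sections as above.
Suppose that their $L^2$ norms on unit balls are uniformly bounded and that $\sup\abs{P_{h_i}u_i}\le C(1+\sup\abs{u_i})$.
Then $\sup\abs{u_i}$ is bounded.
For any choice of translations, a subsequence converges locally uniformly to a continuous section $u$, and $P_{h_i}u_i\to Pu$ weakly in $L^2_{\mathrm{loc}}$.
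\end{corollary}

\begin{proof}
Averaging Proposition~\ref{prop:holder} over a ball of radius $\epsilon$ gives
\[
 \sup\abs{u_i}\le C\epsilon^{-2}+C(\epsilon+h_i)^{1/2}(1+\sup\abs{u_i}).
\]
For small $\epsilon$ this is a uniform bound.
The Arzel\`a--Ascoli argument gives the subsequence.
For the last claim, let $\chi_i$ be the lattice version of a fixed cut-off function $\chi$.
The sections $(P_{h_i}+\mu_0)(\chi_iu_i)$ are bounded in $L^2$.
By Proposition~\ref{prop:resolvent}, any weak limit $y$ of them satisfies $\chi u=(P+\mu_0)^{-1}y$.
\end{proof}

\subsection{Low modes and boundary values}

Let $\lambda>0$ be such that $\pm\lambda$ are not eigenvalues of $L$.
Let $\Pi^\lambda$ and $\Pi^{<-\lambda}$ be the spectral projections of $L$ for $(-\lambda,\lambda)$ and $(-\infty,-\lambda)$, with images $V^\lambda$ and $V^{<-\lambda}$.
A subscript $h$ denotes the same objects for $L_h$, extended by zero on $V_h^\perp$.
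For a finite-dimensional space $W'$ of smooth sections over $X$, put
\begin{align*}
 U'&:=\{u\in L^2_1(X)\mid Pu\in W',\ \Pi^{<-\lambda}(u|_Y)=0\},\\
 U_h'&:=\{(u,g)\mid P_h(u,g)\in\pi W',\ \Pi_h^{<-\lambda}r_h(u,g)=0\}.
\end{align*}

\begin{proposition}\label{prop:low}
As $h\to0$, we have $\Pi_h^\lambda\to\Pi^\lambda$ and $L_h\Pi_h^\lambda\to L\Pi^\lambda$ in norm, and $\Pi_h^\lambda$ is uniformly bounded from $L^2$ to $L^\infty$.
If $\lambda$ is large and $h$ is small, then the following also hold.
\begin{enumerate}
\item The map $(P_h,\Pi_h^{<-\lambda}r_h)$ from $\Gamma_h(X)\oplus\gamma_-V_h$ to $\Gamma_h(X)\oplus V_h^{<-\lambda}$ is onto.
\item There are isomorphisms $U'\to U_h'$, $u\mapsto(u_h,g_h)$, uniformly bounded into $L^\infty$, such that in $L^2$
\[
 u_h\to u,\qquad P_h(u_h,g_h)=\pi Pu\to Pu,\qquad \Pi_h^\lambda r_h(u_h,g_h)\to\Pi^\lambda(u|_Y).
\]
\end{enumerate}
\end{proposition}

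\begin{proof}
Proposition~\ref{prop:resolvent} on $Y$ says that $(L_h+\mu_0\gamma)^{-1}\pi\to(L+\mu_0\gamma)^{-1}$ in norm.
By the resolvent identity, $(L_h-\zeta)^{-1}\pi\to(L-\zeta)^{-1}$ locally uniformly off the spectrum of $L$.
Contour integration gives the first two claims.
The $L^\infty$ bound is Corollary~\ref{cor:compact} applied to eigenvectors, regarded as constant in $t$.

Let $\mathbf 1$ be the characteristic function of the end of $\hX$, and put $P^\lambda:=P+\lambda\gamma\mathbf 1$.
This operator is Fredholm.
The $L^2$ solutions of $P^\lambda u=y$ with $y$ supported in $X$ correspond, by restriction, to the solutions of $Pu=y$ on $X$ with $\Pi^{<-\lambda}(u|_Y)=0$.
The same holds for $P_h^\lambda:=P_h+\lambda\gamma\mathbf 1$.
The cokernel of $P^\lambda$ is the space of solutions of $P^*v=0$ on $X$ with $\gamma v|_Y\in V^{<-\lambda}$.
These finite-dimensional spaces decrease with $\lambda$, and their intersection is zero by unique continuation.
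So $P^\lambda$ is onto for large $\lambda$.

Put $\mathcal R:=(P+\mu_0)^{-1}$ and $\mathcal R_h:=(P_h+\mu_0)^{-1}\pi$, and consider on $L^2(\hX)$ the operators
\[
 \mathcal T:=1+(\lambda\gamma\mathbf 1-\mu_0)\mathcal R,\qquad
 \mathcal T_h:=1+(\lambda\gamma\mathbf 1-\mu_0)\mathcal R_h .
\]
Then $\mathcal T=P^\lambda\mathcal R$, while $\mathcal T_h$ is $P_h^\lambda\mathcal R_h$ on $\Gamma_h$ and the identity on $\Gamma_h^\perp$.
Since $\mathcal T_h\to\mathcal T$ in norm, $\mathcal T_h$ is onto and has the index of $\mathcal T$.
Assertion (1) follows, because $r_h$ is onto.

Let $\mathcal T^\dagger$ be a right inverse of $\mathcal T$.
For $y\in\mathcal T^{-1}(W')$, put
\[
 y_h:=y+\mathcal T^\dagger(\mathcal T_h\mathcal T^\dagger)^{-1}(\pi\mathcal Ty-\mathcal T_hy).
\]
Then $y_h\to y$ and $\mathcal T_hy_h=\pi\mathcal Ty$.
By a dimension count, $y\mapsto y_h$ is an isomorphism onto $\mathcal T_h^{-1}(\pi W')\subset\Gamma_h$.
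Sending $\mathcal Ry$ to $\mathcal R_hy_h$ defines the map in (2).
It converges in $L^2(\hX)$ and is bounded into $L^\infty$ by Corollary~\ref{cor:compact}.
On the end, the low modes of $\mathcal R_hy_h$ evolve by $e^{-t(L_h+\lambda)}$, so their convergence in $L^2$ implies convergence of their initial values.
\end{proof}

\section{The Conley index and relative classes}\label{sec:conley}

In this section, we recall Manolescu's construction in a form suited to changing neighbourhoods.

A \emph{system} $\cS=(v,f,r)$ consists of a smooth vector field $v$ on $V$, a continuous map $f\colon U\to W$ and a linear map $r\colon U\to V$, where $U,V,W$ are finite-dimensional representations of $G$.
We write $x\cdot t$ for the flow of $-v$.
A \emph{solution} is either a complete orbit, or a zero $e$ of $f$ together with the forward orbit of $r(e)$.
Compact $G$-invariant sets $A\subset V$ and $B\subset U$ form an \emph{isolating pair} if every solution contained in $(A,B)$ is contained in their interiors.

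We use the standard facts about the Conley index~\cite{Sal}, in their equivariant form~\cite{Floer}.
The maximal invariant set of $A$ has an index pair $(N,N_0)$ in $A$.
The quotients $I=N/N_0$ of any two index pairs are related by a homotopy equivalence defined by flowing for a long time.
For a family of flows over a short parameter interval, the index of each member includes into the index of the family by a homotopy equivalence.

For small $\epsilon$ and large $T$, put
\[
 \Omega:=\{e\in B\mid\abs{f(e)}<\epsilon,\ r(e)\cdot[0,T]\subset A,\ r(e)\cdot[T,2T]\subset N\setminus N_0\}.
\]
Identify the open $\epsilon$-ball with $W$, and define $\Psi\colon S^U\to S^W\wedge I$ to be $(f(e),r(e)\cdot2T)$ on $\Omega$ and the base point elsewhere.
This is the map of~\cite{Man03,Kha} followed by the flow.

\begin{lemma}\label{lem:conley}
The map $\Psi$ is continuous.
Up to homotopy equivalence, $(I,\Psi)$ depends only on the set of solutions in $(A,B)$.
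It is unchanged by a deformation of the system during which $(A,B)$ remains isolating.
\end{lemma}

\begin{proof}
Consider $e\in B$ with $\abs{f(e)}\le\epsilon$ whose orbit stays in $A$ up to a time $T'\ge2T$.
If $\epsilon$ is small and $T$ is large, then $e$ is interior to $B$, the orbit is interior to $A$ on $[0,T'-T]$, and it is interior to $N\setminus N_0$ on $[T,T'-T]$.
Otherwise a limit of counterexamples would be a solution violating the same conditions.
Since orbits leave $N$ only through $N_0$, it follows that $\Omega$ is open.
Since $N_0$ is positively invariant in $N$, the map $\Omega\to W\times(N\setminus N_0)$ is proper.
Thus $\Psi$ is continuous, and it varies continuously with $\epsilon$ and $T$.

Suppose that two isolating pairs contain the same solutions, and take $N$ inside both.
The same limit argument shows that the two sets $\Omega$ coincide.
The first paragraph also shows that the flow equivalence to another index pair carries $\Psi$ to the map for that pair, with a longer time.
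For a deformation, apply the construction with the parameter included, over short intervals.
\end{proof}

We call $(I,\Psi)$ a \emph{suspension of $(I',\Psi')$ by $V''$} if $I\simeq I'\wedge S^{V''}$ and, under this equivalence, $\Psi$ is homotopic to the smash product of $\Psi'$ with a linear isomorphism $U''\to W''\oplus V''$.

\begin{lemma}\label{lem:reduction}
Suppose that $V=V'\oplus V^+\oplus V^-$ and $W=W'\oplus W''$, with the following properties.
The field $v$ is the product of a field $v'$ on $V'$, a positive symmetric operator on $V^+$ and a negative one on $V^-$.
The component $f''$ is linear, and $(f'',r^-)\colon U\to W''\oplus V^-$ is onto.
Let $\cS'$ be the system $(v',f',r')$, with $f'$ and $r'$ restricted to the kernel of $(f'',r^-)$.
Then bounded solutions of $\cS$ and of $\cS'$ correspond.
For isolating pairs with corresponding solutions, the invariants of $\cS$ are a suspension of those of $\cS'$ by $V^-$.
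\end{lemma}

\begin{proof}
Write $e=e'+e''$ along the kernel and a complement.
A bounded solution has $x^-=0$, and hence $e''=0$.
Its component $x^+$ is zero or is determined by $r^+(e')$.
This gives the correspondence.
By Lemma~\ref{lem:conley}, we may use the product of the isolating pair of $\cS'$ with large balls.
Replace $f'(e)$, $r'(e)$ and $r^+(e)$ by $f'(e'+se'')$, $r'(e'+se'')$ and $sr^+(e)$.
The product pair is isolating for all $s\in[0,1]$.
At $s=0$, the system is the product of $\cS'$ and a linear system whose index is $S^{V^-}$ and whose map is the isomorphism $(f'',r^-)$.
\end{proof}

\section{The continuum equations}\label{sec:continuum}

In this section, we bound the solutions of \eqref{eq:continuum} and relate them to Manolescu's invariants.

\subsection{A linear estimate}

Let $\norm{u}_k$ be the larger of $\norm{u}_{L^2_k(X)}$ and $\sup_t\norm{u(t)}_{L^2_k(Y)}$.
On $\R\times Y$, terms involving $X$ are omitted.

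\begin{lemma}\label{lem:linear}
For real $k\ge0$ and $u\in L^2_{1,\mathrm{loc}}$, we have
\[
 \norm{u}_{L^2_{k+1}(X)}+\sup_t\norm{u(t)}_{L^2_{k+1/2}(Y)}\le C_k\bigl(\norm{Pu}_k+\norm{u}_0\bigr).
\]
A sequence for which the right-hand side is bounded has limits, with convergence in $L^2_k$ on $X$ and, locally uniformly in $t$, on the slices.
\end{lemma}

\begin{proof}
Off the kernel of $L$, the norm of $e^{-t\abs{L}}\colon L^2_k\to L^2_{k+1/2}$ is $O(t^{-1/2}e^{-ct})$, which is integrable.
Duhamel's formula from $t=+\infty$ bounds the negative modes.
The elliptic estimate for the boundary condition of Atiyah, Patodi and Singer~\cite{APS} then bounds $u$ on $X$, and hence its trace.
Duhamel's formula from $t=0$, or from $t=-\infty$, bounds the positive modes.
The kernel is controlled by $\norm{u}_0$.
The equation also bounds $\partial_tu$ in $L^2_{k-1/2}(Y)$, so the last claim follows from the theorems of Rellich and Arzel\`a--Ascoli.
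\end{proof}

We fix an integer $m\ge4$, so that $L^2_m$ is an algebra on $X$ and on $Y$.

\subsection{Comparison with the Coulomb gauge}

On $Y$, write $b=b_\perp+d\theta$ with $d^*b_\perp=0$.
On $X$, write $a=a_\perp+d\theta$, where $a_\perp$ and its pull-back to $Y$ are both co-closed.
This is the double Coulomb slice of Khandhawit~\cite{Kha}.
We call $(b_\perp,\phi)$ and $(a_\perp,\phi)$ the \emph{Coulomb part}, and the remaining components of $u^+$ the \emph{gauge part}.
The operator $\ell$ preserves this splitting.
Let $d\xi(\phi)$ be the exact part of $\tau(\phi)$, where $\xi(\phi)$ has mean zero.
Manolescu's flow is
\begin{equation}\label{eq:coulomb}
 -\partial_t(b_\perp,\phi)=\bigl({*db_\perp}+\tau(\phi)-d\xi(\phi),\ D_Y\phi+b_\perp\cdot\phi+\xi(\phi)\phi\bigr).
\end{equation}
We use the following compactness theorem; see \cite[Proposition~1]{Man03} and \cite[Section~4]{Kha}.

\begin{theorem}[Manolescu, Khandhawit]\label{thm:compactness}
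Consider the complete orbits of \eqref{eq:coulomb}, and the Seiberg--Witten solutions on $X$ in the double Coulomb slice followed by forward orbits of \eqref{eq:coulomb}.
Those along which the Chern--Simons--Dirac functional and $\sup\abs{\phi}$ stay bounded satisfy a uniform bound in every Sobolev norm, on $X$ and on each slice.
\end{theorem}

The gauge part is governed by an invertible linear problem.

\begin{lemma}\label{lem:gauge}
The operator $\ell$ is invertible on the gauge part.
An exact form $d\theta$ on $X$ is uniquely determined by $D(d\theta)\in L^2_m$ and by the negative spectral part of its boundary value in $L^2_{m+1/2}$.
Any function and any negative gauge part can be prescribed in this way.
\end{lemma}

\begin{proof}
The eigenvalues of $\ell$ on the gauge part are $1$ and $(1\pm\sqrt{1+4\nu})/2$, where $\nu>0$ runs over the eigenvalues of the Laplacian on functions.
In particular, none is zero and the positive ones are at least $1$.
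The operator $\theta\mapsto e^{-\rho}d^*(e^\rho d\theta)$ is self-adjoint on $L^2(\hX,e^\rho)$.
Its essential spectrum is $[1/4,\infty)$ and its kernel is zero, so it is invertible.

If both data vanish, then $d\theta$ extends to a solution on $\hX$ that decays like $e^{-t}$.
After subtracting a constant, $\theta$ lies in this kernel, so $d\theta=0$.
For existence, first choose any $\theta$ with the required boundary value.
Then correct it by solving on $\hX$ with a source supported in $X$.
The correction has no negative modes, and its regularity follows from Lemma~\ref{lem:linear}.
\end{proof}

In the same way, Definition~\ref{def:correction} implies that $(\psi,z)$ on $X$ is freely and uniquely determined by $D'\psi+z$, by $\pr\psi$ and by the negative part of $\psi|_Y$.

We now deform the nonlinear term.
For $0\le s\le1$, let $Q_s$ be obtained from $Q$ by replacing its spinor component with
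\begin{align*}
 &(a_\perp+s\,d\theta)\cdot\phi&&\text{on }X,\\
 &(b_\perp+s\,d\theta)\cdot\phi+\bigl(sc+(1-s)\xi(\phi)\bigr)\phi&&\text{on the cylinder}.
\end{align*}
For $-1\le s\le0$, let $Q_s$ be obtained from $Q_0$ by replacing $\tau$ with $\tau+s\,d\xi$ on the cylinder.
Thus $Q_1=Q$, while $Q_{-1}$ involves only the Coulomb part and is the nonlinear term used by Manolescu.

\begin{proposition}\label{prop:apriori}
There is $R_0$ with the following property.
For $s\in[-1,1]$, every solution of \eqref{eq:continuum} with $Q_s$ in place of $Q$ and $\norm{u}_m<\infty$ satisfies $\norm{u}_m,\ \sup\abs{u},\ \abs{z}\le R_0$.
\end{proposition}

\begin{proof}
The mirror equation is linear, and $\kappa-\ell_0$ is invertible.
So a bounded mirror field vanishes on $\R\times Y$ and decays on $\hX$.
Definition~\ref{def:correction} gives $u^-=0$ and $z=0$.

Let $s\ge0$.
The exact part of the equation for $b$ is $\partial_td\theta=dc-d\xi$.
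We may therefore normalise $\theta$ so that it is continuous at $t=0$ and $\partial_t\theta=c-\xi$.
Then $\phi':=e^{s\theta}\phi$ satisfies
\[
 \partial_t\phi'=\bigl(s(c-\xi)-sc-(1-s)\xi\bigr)\phi'-(D_Y+b_\perp)\phi'=-(D_Y+b_\perp+\xi)\phi' .
\]
Hence $(b_\perp,\phi')$ solves \eqref{eq:coulomb}, and $(a_\perp,\phi')$ solves the Seiberg--Witten equations on $X$.
For $s\le0$ the same holds with $\phi'=\phi$.
Theorem~\ref{thm:compactness} bounds these fields uniformly.

The gauge part solves the linear problem of Lemma~\ref{lem:gauge}, with sources given by $a_\perp$ and $\xi(\phi)=\xi(\phi')$.
Duhamel's formula bounds its negative modes, the lemma bounds it on $X$, and Duhamel's formula bounds its positive modes.
Finally, $\phi$ is bounded because $\phi'$ and $d\theta$ are.
\end{proof}

For $s=1$, elliptic regularity shows that the proposition applies to every bounded weak solution.

\subsection{Nonlinear terms of finite rank}

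Choose operators $J_j$ on $L^2(Y,E)$ and on $L^2(X,E)$ as follows.
They preserve $E^\pm$ and have finite-dimensional images consisting of smooth sections.
They are uniformly bounded on $L^\infty$ and on each $L^2_k$, and they converge strongly to the identity on $C^0$ and on each $L^2_k$.
On $Y$, we take $e^{-L^2/j}$ followed by a sufficiently high spectral cut-off.
On $X$, we extend to the double by Seeley's operator~\cite{See}, apply a truncated heat operator, and restrict.
On $\hX$, we let $J_j$ act on $X$ and on each slice separately.
Put
\[
 Q^j(u):=J_jQ(J_ju)\ \text{ on }X,\qquad n^j(x):=J_jn(J_jx)\ \text{ on }Y,
\]
and let $Q^j:=\gamma n^j$ on the cylinder.

Let $\lambda$, $W'$ and $U'$ be as in Proposition~\ref{prop:low}.
Assume that $W'$ contains $H_1$ and is the sum of its parts in $\Gamma(E^+)$, $\Gamma(i\R)$ and $\Gamma(i\Lambda^+\oplus\Sp^-)$.
Let $p$ be the $L^2_m$-orthogonal projection onto $W'$.
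We call $W'$ large if it contains a late member of a fixed increasing sequence of subspaces with dense union.
The \emph{spectral system} of a nonlinear term $Q$ lives on $V^\lambda$, $U'\oplus H_1$ and $W'\oplus H_2$, and is given by
\[
 v(x)=Lx+\Pi^\lambda n(x),\quad f(u,z)=(Pu+pQ(u)+z,\pr u),\quad r(u,z)=\Pi^\lambda(u|_Y).
\]
Continue the high modes of $u|_Y$ by the linear flow.
Then its solutions become solutions of \eqref{eq:continuum} with nonlinear terms $pQ$ and $\Pi^\lambda n\Pi^\lambda$.

The same formulae for the Coulomb part alone give the approximation $(I^\lambda,\Psi^\lambda)$ of~\cite{Man03,Kha,Man16}, with large Sobolev balls as the isolating pair.
By definition,
\begin{equation}\label{eq:swf}
 \SWF(Y)=\Sigma^{-V^0_\lambda-n(Y)\C}I^\lambda ,
\end{equation}
and $\Psi^\lambda$ represents the relative Bauer--Furuta invariant.
Here $V^0_\lambda$ is spanned by the Coulomb modes with eigenvalues in $(-\lambda,0]$, and $n(Y)$ is a rational number depending on the metric.
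If $G=\Pin(2)$, read $n(Y)\C$ as $\frac12n(Y)\mathbb H$.

Fix $R>R_1>R_0$.
Let $\cK_j$ be the set of solutions of \eqref{eq:continuum} with $Q^j$ in place of $Q$ such that $\norm{u}_0<\infty$, $\sup\abs{J_ju}\le R$ and $\abs{z}\le R$.

\begin{proposition}\label{prop:finite-rank}
Let $j$, $\lambda$ and $W'$ be large, and let $V^\lambda$ and $W'$ contain the images of $J_j$.
\begin{enumerate}
\item On $\cK_j$ we have $\norm{u}_m,\ \sup\abs{u},\ \sup\abs{J_ju},\ \abs{z}\le R_1$.
\item The pair $(A,B)$ on which the $L^2_m$ norms and $\abs{z}$ are at most $R$ is isolating for the spectral system of $Q^j$, and its set of solutions is $\cK_j$.
\item The invariants of this pair are a suspension of $(I^\lambda,\Psi^\lambda)$ by the span of the negative gauge and mirror modes in $V^\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $u_j\in\cK_j$ with $j\to\infty$.
Then $Pu_j$ is uniformly bounded.
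Since $J_j\to1$ in norm from $L^2_{1/2}$ to $L^2$, we have
\[
 \norm{u_j}_0\le\norm{J_ju_j}_0+o(1)\norm{u_j}_{1/2}.
\]
So Lemma~\ref{lem:linear} bounds $\norm{u_j}_{1/2}$.
As $J_ju_j$ is bounded in $L^\infty$, the Moser product inequality gives $\norm{Q^j(u_j)}_k\le C_k(1+\norm{u_j}_k)$.
Repeated use of the lemma bounds $\norm{u_j}_{m+1}$.
Every limit solves \eqref{eq:continuum}, and (1) follows from Proposition~\ref{prop:apriori}.

Join $Q_{-1}$ to $Q_1$ through $Q_s$, and then $Q_1$ to $Q^j$ linearly.
Consider solutions of the spectral systems along this path that lie in $L^2_m$-balls of any fixed radius, as $j$, $\lambda$ and $W'$ increase.
Lemma~\ref{lem:linear} provides limits, and each limit solves the equations for some $Q_s$.
Hence such solutions eventually satisfy the bounds in (1).
So $(A,B)$ is isolating along the whole path.
For $Q^j$ the projections have no effect, and (2) follows.

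For $Q_{-1}$, apply Lemma~\ref{lem:reduction} with the Coulomb part as $V'$, and with the gauge and mirror equations as $f''$.
By Lemma~\ref{lem:gauge} and the sentence after it, $(f'',r^-)$ is onto.
Moreover, taking the Coulomb part identifies its kernel with the domain of Manolescu's approximation.
Thus the reduced system is his.
He uses large balls in $L^2_{m+1}(X)$ and $L^2_{m+1/2}(Y)$, which contain the same solutions by the previous paragraph and Lemma~\ref{lem:linear}.
Lemma~\ref{lem:conley} now gives (3).
\end{proof}

\section{The Floer spectrum of the lattice equations}\label{sec:main}

In this section, we compare $\cS_h$ with the spectral system of $Q^j$.
We keep $R>R_1>R_0$.

\begin{lemma}\label{lem:box}
There is $j_0$ such that the following holds for $j\ge j_0$, $h\le1/j_0$ and $s\in[0,1]$.
Every solution in the box of radius $R$ of the lattice system with nonlinear term $(1-s)Q+sQ^j$ satisfies $\sup\abs{u},\ \sup\abs{J_ju},\ \abs{z}\le R_1$.
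\end{lemma}

\begin{proof}
Take a sequence of such solutions with $j_i\to\infty$ and $h_i\to0$.
The sections $P_{h_i}u_i$ are uniformly bounded, because $J_j$ and $\pi$ are uniformly bounded on $L^\infty$.
By Corollary~\ref{cor:compact}, limits $u$ exist in the sense of locally uniform convergence.
Along the same subsequence, $J_{j_i}u_i\to u$ and the nonlinear terms converge to $Q(u)$, locally uniformly.
Thus every limit is a bounded solution of \eqref{eq:continuum}, and Proposition~\ref{prop:apriori} bounds it by $R_0$.
\end{proof}

Fix $\delta>0$ below all positive eigenvalues of $L$.
Let $V_h^-$ be the span of the eigenvectors of $L_h$ with eigenvalue less than $\delta$.

\begin{theorem}\label{thm:main}
For every $R>R_0$ and $\Lambda\ge1$ there is $h_0>0$ with the following property.
For every mesh of size $h<h_0$, the box of radius $R$ is an isolating pair for $\cS_h$, and its invariants $(I_h,\Psi_h)$ are a suspension of $(I^\lambda,\Psi^\lambda)$.
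In particular, there is a $G$-equivariant isomorphism
\[
 \SWF(Y)\cong\Sigma^{-V_h^- - n(Y)\C}\,I_h
\]
under which $\Psi_h$ represents the relative Bauer--Furuta invariant of $X$.
\end{theorem}

\begin{proof}
Fix $j\ge j_0$, $\lambda$ and $W'$ such that Propositions~\ref{prop:low} and~\ref{prop:finite-rank} apply.
Write $J=J_j$, and let $\cS'$ be the spectral system of $Q^j$.
From now on only $h$ varies.

By Lemma~\ref{lem:box}, the box is isolating for $\cS_h$, and we may replace $Q$ by $Q^j$.
After that, we may shrink the box by imposing $\abs{Ju}\le R$, since this removes no solution.
Call the smaller pair $(A_h,B_h)$.

We next deform $\pi n^j(x)$ linearly to $\Pi_h^\lambda n^j(\Pi_h^\lambda x)$.
On $Y$ we have $J=\Pi^\lambda J\Pi^\lambda$.
By Proposition~\ref{prop:low}, the deformed terms are bounded in $L^\infty$ and converge to $n^j$ in $L^2$, uniformly on bounded sets.
Corollary~\ref{cor:compact} and Proposition~\ref{prop:finite-rank}(1) therefore give the following statement.
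\begin{itemize}
\item[$(*)$] Let $(u_i,z_i)$ be uniformly bounded solutions of the deformed systems, with $h_i\to0$ and $\sup\abs{Ju_i},\abs{z_i}\le R$.
Then all their limits lie in $\cK_j$.
In particular, they eventually lie in the interior of $(A_{h_i},B_{h_i})$.
\end{itemize}
So $(A_h,B_h)$ remains isolating during this deformation when $h$ is small.

The final system satisfies the hypotheses of Lemma~\ref{lem:reduction}.
Its flow is linear on the high modes of $L_h$.
Its map $f$ is linear modulo $\pi W'\oplus H_2$, and the required surjectivity is Proposition~\ref{prop:low}(1).
The reduced system $\cS_h'$ lives on $V_h^\lambda$, $U_h'\oplus H_1$ and $\pi W'\oplus H_2$.
Identify these with the spaces of $\cS'$ by means of $\Pi_h^\lambda$, Proposition~\ref{prop:low}(2) and $\pi$.
Then $\cS_h'\to\cS'$ uniformly on bounded sets.
Hence, for small $h$, the pair $(A,B)$ of Proposition~\ref{prop:finite-rank} is isolating along the segment from $\cS_h'$ to $\cS'$.

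It remains to check that the solutions in $(A_h,B_h)$ correspond to the solutions of $\cS_h'$ in $(A,B)$.
The former have limits in $\cK_j$ by $(*)$, so their reductions lie in $(A,B)$ for small $h$.
The latter have limits that solve $\cS'$ in $(A,B)$, and hence belong to $\cK_j$.
Their lifts therefore satisfy $\abs{Ju},\abs{z}\le R$ for small $h$.
The lifts are bounded in $\norm{\cdot}_0$ by Proposition~\ref{prop:low}, since the high modes decay, and thus in $L^\infty$ by Corollary~\ref{cor:compact}.
So $(*)$ places them in $(A_h,B_h)$.

By Lemmata~\ref{lem:conley} and~\ref{lem:reduction}, $(I_h,\Psi_h)$ is a suspension of the invariants of $\cS'$ by $V_h^{<-\lambda}$.
By Proposition~\ref{prop:finite-rank}(3), it is a suspension of $(I^\lambda,\Psi^\lambda)$ by the sum $V''$ of $V_h^{<-\lambda}$ and the negative gauge and mirror modes in $V^\lambda$.
The gauge and mirror parts of $L$ have no kernel.
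Convergence of the spectral projections therefore gives $V''\oplus V^0_\lambda\cong V_h^-$, and the formula follows from \eqref{eq:swf}.
\end{proof}

\section{Gluing}\label{sec:gluing}

In this section, we cut the lattice models into pieces.
The radius $R$ and the mesh are always chosen so that Theorem~\ref{thm:main} applies to the man
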